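\documentclass[11pt]{article}
\usepackage[textwidth=500pt,textheight=665pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,cite}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gr}{\mathbb G}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\tG}{\tilde G}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{A convergence proof for the lace expansion on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
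We prove the triangle condition for sufficiently spread-out percolation on every transitive graph whose volume growth has dimension $d>6$, and the bubble condition for sufficiently spread-out self-avoiding walk when $d>4$. We also prove the triangle condition for finite transitive expanders of large degree. In place of Fourier analysis, the proof uses the product rule for commutators and H\"older's inequality for a trace.
\end{abstract}

\section{Introduction and main result}

Mean-field critical behaviour for percolation follows from the triangle condition \cite{AN84,BA91}. Hara and Slade \cite{HS90} verified this condition on $\Z^d$ by means of the lace expansion, both for the nearest-neighbour model with $d$ large ($d\ge 11$ suffices \cite{FH17}) and for sufficiently spread-out models with $d>6$. For self-avoiding walk there is a parallel theory for $d>4$, based on the bubble condition \cite{BS85,HS92}.

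The same behaviour is expected on every transitive graph whose volume growth has dimension above $6$, respectively $4$. This has been confirmed for several classes of nonamenable graphs (e.g., \cite{Scho01,NP12,Hutc19saw,Hutc19hyp,Hutc20}), by methods which depend on nonamenability. To our knowledge, it has not been confirmed for any Cayley graph of an amenable group that is not virtually abelian, such as a Heisenberg group, a lamplighter group, or a group of intermediate growth. The lace expansion can be derived on any graph, and the difficulty is its convergence. The existing proofs use the Fourier transform, or fine properties of the Green function of $\Z^d$ \cite{HHS03,BHK18}. The recent alternative approaches of \cite{DMPS26,Blan26} are also set on $\Z^d$.

In this paper we prove convergence of the lace expansion on an arbitrary unimodular transitive graph, assuming only that the triangle or bubble diagram of simple random walk is small. The argument has features in common with Slade's proof \cite{Slad22} of $|x|^{-(d-2)}$ decay for weakly self-avoiding walk on $\Z^d$. There, the two-point function is compared with a tuned random walk Green function, as in \cite{HHS03}. Spatial weights then become derivatives of a Fourier transform, which are estimated by the product rule and power counting. Our analogues of these steps do not need commutativity.

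Let $\Gr$ be a connected, locally finite, vertex-transitive simple graph, with vertex set $V$, degree $\Omega\ge1$, and a fixed vertex $o$. Let $D(x,y)=1/\Omega$ if $x,y$ are adjacent, and otherwise $D(x,y)=0$. Functions on $V\times V$ are called \emph{kernels}. They are multiplied as matrices, with identity $I$. We treat two models together.
\begin{itemize}
\item For \emph{percolation}, each edge is open independently with probability $p=z/\Omega$, and $G_z(x,y)$ is the probability that $x$ and $y$ are joined by an open path. We set $q=3$.
\item For \emph{self-avoiding walk}, $G_z(x,y)=\sum_\omega (z/\Omega)^{|\omega|}$, where the sum is over self-avoiding walks from $x$ to $y$ and $|\omega|$ is the number of steps. We set $q=2$.
\end{itemize}
Let $\chi(z)=\sum_x G_z(o,x)$ and $z_c=\sup\{z:\chi(z)<\infty\}$. For percolation on an infinite graph, $z_c/\Omega$ is the usual critical probability $p_c$ (see \cite{DT16}). The \emph{triangle condition} ($q=3$) and the \emph{bubble condition} ($q=2$) state that the matrix power $G_{z_c}^q(o,o)$ is finite.

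The \emph{spread-out graph} $\Gr_L$ has vertex set $V$, with $x,y$ adjacent if $0<\dist(x,y)\le L$. We write $v(r)$ for the number of vertices in a ball of radius $r$ in $\Gr$.

\begin{theorem}
\label{thm:main}
Let $\Gr$ be an infinite transitive graph.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $v(r)\ge cr^d$ for some $c>0$ and all $r\ge 1$. For all sufficiently large $L$, percolation on $\Gr_L$ obeys the triangle condition if $d>6$, and self-avoiding walk on $\Gr_L$ obeys the bubble condition if $d>4$.
\item With no assumption on $v(r)$, both conditions hold on the Cartesian power $\Gr^n$ for all sufficiently large $n$.
\end{enumerate}
\end{theorem}

In particular, every finitely generated group whose growth is superpolynomial, or polynomial of degree at least $7$, has a Cayley graph on which the triangle condition holds. With $\mathcal C$ the cluster of $o$, the triangle condition implies that
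\begin{equation}
\mathbb E_p|\mathcal C|\asymp (p_c-p)^{-1}\quad (p\uparrow p_c),\qquad
\mathbb P_{p_c}(|\mathcal C|\ge n)\asymp n^{-1/2},\qquad
\mathbb P_p(|\mathcal C|=\infty)\asymp p-p_c\quad (p\downarrow p_c);
\end{equation}
see \cite{AN84,BA91} and, for transitive graphs, \cite{Scho01,Hutc20,Hutc22}.

Let $\Gamma$ be the automorphism group of $\Gr$. A kernel is \emph{invariant} if $X(\gamma x,\gamma y)=X(x,y)$ for all $\gamma\in\Gamma$. The graph is \emph{unimodular} if the Haar measure of $\Gamma$ is both left and right invariant. An equivalent condition is the \emph{mass-transport principle}: $\sum_x X(o,x)=\sum_x X(x,o)$ for all nonnegative invariant $X$. Cayley graphs, and finite or amenable transitive graphs, are unimodular \cite[Chapter~8]{LP16}.

Theorem~\ref{thm:main} is a consequence of the following infrared bound. For $\mu\in[0,1)$ and $z\in[0,z_c)$, let
\begin{equation}
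C_\mu=(I-\mu D)^{-1},\qquad \beta(\mu)=(D^2C_\mu^q)(o,o),\qquad \mu_z=1-\frac1{\chi(z)} .
\end{equation}
Both $\beta(\mu)$ and $\mu_z$ are increasing functions, and we set $\beta(1)=\lim_{\mu\uparrow1}\beta(\mu)$. The symbol $\preceq$ denotes inequality of quadratic forms on $\ell^2(V)$, whereas $\le$ between kernels is meant entrywise.

\begin{theorem}
\label{thm:ir}
There are absolute constants $\beta_0,K>0$ such that the following holds for both models, on every finite or infinite unimodular transitive graph. Suppose that $z\in[0,z_c)$ and $\beta(\mu_z)\le\beta_0$, and let $\eps=\beta(\mu_z)^{1/(2q)}$. Then $|z-\mu_z|\le K\eps$, and
\begin{gather}
\label{e:ir}
(1-K\eps)\,C_{\mu_z}\preceq G_z\preceq (1+K\eps)\,C_{\mu_z},\\
\label{e:tri}
G_z^q(x,y)\le \delta_{x,y}+K\eps\qquad (x,y\in V).
\end{gather}
\end{theorem}

\begin{cor}
\label{cor:exp}
Consider percolation on a finite transitive graph for which the second largest eigenvalue of $D$ is at most $1-\kappa$, with $\kappa>0$. If $z<z_c$ and $\beta'=\chi(z)^3/|V|+8\kappa^{-3}/\Omega$ is at most $\beta_0$, then $G_z^3(x,y)\le\delta_{x,y}+K(\beta')^{1/6}$ for all $x,y$.
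\end{cor}

When $\Omega$ is large depending only on $\kappa$, and $\lambda$ is a small constant, this is the finite-graph triangle condition of \cite{BCHSS05a} at the threshold defined by $\chi(z)=\lambda|V|^{1/3}$. By \cite{BCHSS05a}, the largest cluster at this threshold then has size of order $|V|^{2/3}$. Earlier results for transitive expanders require the girth or the degree to grow with $|V|$ \cite{Nach09,HN17}.

The closest predecessor of Theorem~\ref{thm:ir} is due to Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS05b}, who proved it, with a better error term, for percolation on finite abelian tori. See \cite{Slad06} for self-avoiding walk on $\Z^d$. We take from them the form of the hypothesis and the choice of $\mu_z$, and our weights generalise their weights $1-\cos(k\cdot x)$. The combination of Slade's argument with H\"older's inequality is due to Liu and Slade \cite{LS24}. The relation between such weights and commutators is familiar from noncommutative Dirichlet forms \cite{CS03}. For graphs of superlinear polynomial growth, the limit $z_c\to1$ for percolation on $\Gr_L$ was obtained in \cite{ST24}.

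In place of the Fourier transform we use a trace. Except in the proof of Theorem~\ref{thm:main}, we assume from now on that $\Gr$ is unimodular. The bounded operators on complex $\ell^2(V)$ with invariant kernels form a von Neumann algebra $\Mcal$. By mass transport, $\tr X=X(o,o)$ is a faithful normal trace on $\Mcal$, with $\tr I=1$. Let
\begin{equation}
\|X\|_s=\big(\tr\,(X^*X)^{s/2}\big)^{1/s}\qquad(1\le s<\infty),
\end{equation}
and let $\|X\|_\infty$ be the operator norm. On $\Z^d$, these are the $L^s$ norms of the Fourier transform.

We use the following standard facts \cite{PX03}. H\"older's inequality $\|XY\|_r\le\|X\|_s\|Y\|_t$ holds when $\frac1r=\frac1s+\frac1t$, and $|\tr X|\le\|X\|_1$. The norms increase with $s$, are unchanged by taking the adjoint or the transpose $X^T$, and obey $\|X\|_s\le\|Y\|_s$ if $0\preceq X\preceq Y$. They form a complex interpolation scale, as do the Schatten norms $\|\cdot\|_{S_s}$ defined by the usual trace $\Tr$ on $\ell^2(V)$.

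For invariant kernels we write $|X|=\sum_x|X(o,x)|$ and $(X\circ Y)(x,y)=X(x,y)Y(x,y)$. Then $|X^T|=|X|$ by mass transport, and
\begin{equation}
\label{e:basic}
|X(x,y)|\le\|X\|_1,\qquad \|X\|_\infty\le|X|,\qquad |X\circ Y|=\tr(XY^T)\quad\text{if } X,Y\ge0 .
\end{equation}
For the first inequality, use the polar decomposition to write $X=X_1X_2$ with $\|X_i\|_2^2=\|X\|_1$, note that $\|X_i\|_2$ is the $\ell^2$ norm of any row or column of $X_i$, and apply the Cauchy--Schwarz inequality. The second is the Schur test. Below, $K$ denotes absolute constants whose value may change.

\section{Lace expansion}

The expansions in this section, and the pointwise bounds on their coefficients, are derived without any assumption on the geometry of the graph. We quote them from the literature. Fix $z\in[0,z_c)$ and write $G=G_z$ and $\tG=zDG$. For both models, $G$ is symmetric, and consideration of the first step of a path gives
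\begin{equation}
\label{e:step}
G\le I+\tG .
\end{equation}

For self-avoiding walk, the expansion of Brydges and Spencer \cite{BS85} (see \cite[Chapters~3--4]{Slad06}) provides nonnegative invariant kernels $\Pi^{(N)}$, $N\ge1$. If $\sum_N|\Pi^{(N)}|<\infty$, then $\Pi=\sum_N(-1)^N\Pi^{(N)}$ satisfies
\begin{equation}
\label{e:lacesaw}
G=I+zDG+\Pi G .
\end{equation}
Let $H=G-I$ and, for $m\ge2$, let
\begin{equation}
\Lambda_m(x_1,\dots,x_m)=H(x_1,x_2)\prod_{j=1}^{m-1}H(x_j,x_{j+1})\prod_{j=1}^{m-2}G(x_j,x_{j+2}).
\end{equation}
Then $\Pi^{(1)}(x,y)\le\delta_{x,y}\,z(DH)(x,x)$, and
\begin{equation}
\label{e:diagsaw}
\Pi^{(N)}(x_1,x_N)\le\sum_{x_2,\dots,x_{N-1}}\Lambda_N(x_1,\dots,x_N)H(x_{N-1},x_N)\qquad(N\ge2).
\end{equation}

For percolation, the expansion of Hara and Slade \cite{HS90} (see \cite[Sections~3--4]{BCHSS05b} or \cite[Chapter~10]{Slad06}) provides nonnegative invariant kernels $\Pi^{(N)}$, $N\ge0$. For $M\ge1$, the sum $\Pi_M=\sum_{N=0}^M(-1)^N\Pi^{(N)}$ satisfies
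\begin{equation}
\label{e:laceperc}
G=(I+\Pi_M)(I+\tG)+(-1)^{M+1}R_M,\qquad 0\le R_M\le\Pi^{(M)}\tG .
\end{equation}
The BK inequality gives $\Pi^{(0)}(x,y)\le(1-\delta_{x,y})G(x,y)^2$ and, for $N\ge1$,
\begin{equation}
\label{e:diagperc}
\Pi^{(N)}(x,y)\le\sum \Delta(x,w_0,u_0)
\bigg[\prod_{i=1}^{N}G(w_{i-1},s_i)\tG(u_{i-1},t_i)\bigg]
\bigg[\prod_{i=1}^{N-1}B(s_i,t_i;u_i,w_i)\bigg]
\Delta(y,s_N,t_N).
\end{equation}
The sum is over all vertices other than $x,y$, and
\begin{align}
\Delta(x,w,u)&=G(x,w)G(x,u)G(w,u),\\
\label{e:B}
B(s,t;u,w)&=G(s,u)G(s,t)G(t,w)G(u,w)+\delta_{t,w}\,G(s,u)\sum_aG(a,s)G(a,t)G(a,u).
\end{align}
Note that $B(s,t;u,w)=B(u,w;s,t)$. The usual estimates for sums of these diagrams do use commutativity, so we prove the estimates we need in Section~\ref{sec:diag}.

\section{Proof of main result}

\subsection{Diagrammatic estimate}
\label{sec:diag}

We first define the weights. For an invariant kernel $X$, let
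\begin{equation}
\Ecal_X(f)=\frac12\sum_{x,y}|X(x,y)|\,|f(x)-f(y)|^2 ,
\end{equation}
so that $\Ecal_D(f)=\langle f,(I-D)f\rangle$. Normalise the Haar measure so that the stabiliser of $o$ has mass $1$. For a nonconstant, finitely supported $f:V\to\R$, let
\begin{equation}
\psi_f(x,y)=\frac1{2\Ecal_D(f)}\int_\Gamma\big(f(\gamma x)-f(\gamma y)\big)^2d\gamma ,
\end{equation}
and let $\Psi$ be the set of all these kernels. They are invariant, by right invariance of the Haar measure. By left invariance, $\{\gamma:\gamma o=x\}$ has mass $1$ for every $x$. Therefore, for invariant $X$,
\begin{equation}
\label{e:psiE}
|\psi_f\circ X|=\frac{\Ecal_X(f)}{\Ecal_D(f)},\qquad\text{and in particular}\quad|\psi_f\circ D|=1 .
\end{equation}
The stabiliser of $f$ is a compact open subgroup of $\Gamma$, and its cosets all have the same mass. Each $\psi\in\Psi$ can thus be written as
\begin{equation}
\label{e:Theta}
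\psi(x,y)=\sum_{\theta\in\Theta}(\theta(x)-\theta(y))^2,
\end{equation}
where the countable set $\Theta$ is the $\Gamma$-orbit of a multiple of $f$. It follows that $\sqrt\psi$ obeys the triangle inequality. Since $\psi\le\Omega$ on edges by \eqref{e:psiE}, we have $\psi(x,y)\le\Omega\dist(x,y)^2$.

Let $\Acal\subset\Mcal$ be the space of real invariant kernels for which
\begin{equation}
\|X\|_\Acal=\sup_{\psi\in\Psi}\sum_x\big(1+\sqrt{\psi(o,x)}\big)^2|X(o,x)|
\end{equation}
is finite. By the triangle inequality for $\sqrt\psi$, this is a Banach algebra, with $\|I\|_\Acal=1$. The norm lies between $|X|+\sup_\psi|\psi\circ X|$ and twice this quantity. Our \emph{bootstrap function} is
\begin{equation}
b(z)=\|I-zD-G_z^{-1}\|_\Acal\qquad(z\in[0,z_c)),
\end{equation}
with $b(z)=\infty$ if $G_z$ is not invertible in $\Acal$. Since $G_0=I$, we have $b(0)=0$.

The function $b:[0,z_c)\to[0,\infty]$ is continuous. To see this, note first that $\sum_x\dist(o,x)^2G_z(o,x)<\infty$ for $z<z_c$. For self-avoiding walk this holds because $z_c$ is the radius of convergence of $\chi$. For percolation the sum is at most $\mathbb E_p|\mathcal C|^3$, which is finite by the tree-graph inequality \cite{AN84}. Each $G_z(o,x)$ is increasing and continuous on $[0,z_c)$, so $z\mapsto G_z$ is continuous in $\Acal$ by dominated convergence. Finally, in a Banach algebra the invertible elements form an open set, on which inversion is continuous, and the norm of the inverse diverges at the boundary of this set.

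The next lemma is needed for the one percolation diagram that is not built from series and parallel compositions.

\begin{lemma}
\label{lem:tet}
If $Z,A_1,A_2,A_3\in\Mcal$ have nonnegative entries, then
\begin{equation}
\label{e:tet}
\sum_{s,t,u}Z(s,o)Z(t,o)Z(u,o)A_1(s,t)A_2(t,u)A_3(u,s)\le\|Z\|_3^3\prod_{i=1}^3\|A_i\|_{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
We interpolate, as in the proof of the Kato--Seiler--Simon inequality \cite[Chapter~4]{Simo05}. Let $X,Y,Z\in\Mcal$ be arbitrary, and let $M_Z$ be multiplication by the function $Z(\cdot,o)\in\ell^2(V)$. By \eqref{e:basic},
\begin{equation}
\label{e:end1}
\|XM_ZY\|_{S_\infty}\le\|X\|_\infty\|Z\|_1\|Y\|_\infty .
\end{equation}
Let $U=(X^*X)\circ(YY^*)^T$. By Schur's product theorem, $U\in\Mcal$ and $U\succeq0$. Also, $\tr U=\|X\|_2^2\|Y\|_2^2$. Hence
\begin{equation}
\label{e:end2}
\|XM_ZY\|_{S_2}^2=\sum_{x,y}\overline{Z(x,o)}\,U(x,y)Z(y,o)=\tr(Z^*UZ)\le\|X\|_2^2\|Z\|_\infty^2\|Y\|_2^2 .
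\end{equation}
Multilinear complex interpolation \cite[Theorem~4.4.1]{BL76}, with weight $\frac13$ on \eqref{e:end1} and $\frac23$ on \eqref{e:end2}, gives
\begin{equation}
\label{e:S3}
\|XM_ZY\|_{S_3}\le\|X\|_3\|Z\|_3\|Y\|_3 .
\end{equation}
Now use the polar decomposition to write $A_i=X_iY_i$ with $\|X_i\|_3^2=\|Y_i\|_3^2=\|A_i\|_{3/2}$. Since $M_Z$ is a Hilbert--Schmidt operator, the left-hand side of \eqref{e:tet} equals
\begin{equation}
\Tr(M_ZA_1M_ZA_2M_ZA_3)=\Tr\big((Y_3M_ZX_1)(Y_1M_ZX_2)(Y_2M_ZX_3)\big).
\end{equation}
The lemma follows from H\"older's inequality for Schatten norms and \eqref{e:S3}.
\end{proof}

\begin{prop}
\label{prop:diagram}
Let $z\in[0,z_c)$ with $z\le2$, and suppose that $G=G_z$ is invertible in $\Acal$ and obeys
\begin{equation}
\label{e:hyp}
\|G\|_q\le4,\qquad\|\tG\|_q\le6\eps,\qquad\sup_{\psi\in\Psi}\|\psi\circ G\|_{q/2}\le1100 .
\end{equation}
If $\eps$ is smaller than an absolute constant, then $\sum_N\|\Pi^{(N)}\|_\Acal\le K\eps$ and $b(z)\le K\eps$.
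\end{prop}

\begin{proof}
Fix $\psi\in\Psi$ and let $W=\psi\circ G$. We will prove that
\begin{equation}
\label{e:PiN}
|\Pi^{(N)}|+|\psi\circ\Pi^{(N)}|\le K(N+1)^2(K\eps)^{\max\{1,N-1\}},
\end{equation}
which gives the first conclusion. For self-avoiding walk, \eqref{e:lacesaw} then gives $I-zD-G^{-1}=\Pi$. For percolation, $|R_M|\le z\chi(z)|\Pi^{(M)}|\to0$. With $\Pi=\lim_M\Pi_M$, we obtain $G=(I+\Pi)(I+zDG)$ from \eqref{e:laceperc}, and hence $I-zD-G^{-1}=I-(I+\Pi)^{-1}$. In either case $b(z)\le K\eps$.

Two facts are used throughout the proof of \eqref{e:PiN}. First, when a diagram is summed over all of its vertices but one, the result does not depend on which vertex is held fixed. This is the mass-transport principle. Second,
\begin{equation}
\label{e:split}
\psi(y_0,y_n)\le n\sum_{j=1}^n\psi(y_{j-1},y_j)\qquad(y_0,\dots,y_n\in V).
\end{equation}

\smallskip\noindent\emph{Self-avoiding walk.}
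By \eqref{e:step}, $\|H\|_2\le\|\tG\|_2\le6\eps$. Thus $|\Pi^{(1)}|\le K\eps$, and $\psi\circ\Pi^{(1)}=0$. We sum $\Lambda_m$ over $x_m,x_{m-1},\dots,x_2$ in this order. By the Cauchy--Schwarz inequality, the result is at most
\begin{equation}
\label{e:Lam}
\|H\|_2^2\big(\|G\|_2\|H\|_2\big)^{m-2}\le(K\eps)^m .
\end{equation}
Since the entries of $H$ are at most $6\eps$, this bounds $|\Pi^{(N)}|$.

For $|\psi\circ\Pi^{(N)}|$, we apply \eqref{e:split} in \eqref{e:diagsaw} along $x_1,x_3,x_5,\dots$, with a last step from $x_{N-1}$ to $x_N$ if $N$ is even. In each term, one line becomes an entry of $W$, which is at most $\|W\|_1\le K$. If this line is the last factor $H(x_{N-1},x_N)$, then $\Lambda_N$ remains. If it is $G(x_j,x_{j+2})$, then $\Lambda_{j+1}(x_1,\dots,x_{j+1})\Lambda_{N-j}(x_N,\dots,x_{j+1})$ remains, and we hold $x_{j+1}$ fixed. In both cases \eqref{e:PiN} follows from \eqref{e:Lam}.

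\smallskip\noindent\emph{Percolation.}
By \eqref{e:step}, $\Pi^{(0)}\le G\circ\tG$. Hence $|\Pi^{(0)}|\le\|G\|_2\|\tG\|_2\le K\eps$ and $|\psi\circ\Pi^{(0)}|\le\|W\|_{3/2}\|\tG\|_3\le K\eps$.

Let $N\ge1$. We call the factors $\Delta$, $G(w,s)\tG(u,t)$ and $B$ in \eqref{e:diagperc} \emph{triangles}, \emph{links} and \emph{blocks}. They form a chain of $2N+1$ pieces,
\[
\text{triangle, link, block, link, \dots, block, link, triangle,}
\]
in which consecutive pieces share a pair of vertices. If we cut the chain at such a pair, and sum the part on one side over all its other vertices, we obtain a nonnegative invariant kernel of the pair. Suppose that this part contains $j$ links. We denote its kernel by $Y$ if the piece next to the cut is a link, and otherwise by $X$. We claim that, on either side of the cut,
\begin{equation}
\label{e:parts}
|X|\le K(K\eps)^j,\qquad\|Y\|_{3/2}\le K(K\eps)^j .
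\end{equation}
Neither norm depends on the order of the pair.

A single triangle has kernel $S=G\circ G^2$, and $|S|=\tr G^3\le K$. The addition of a link turns $X$ into $GX\tG$ or $GX\tG^T$, up to transposition of $X$, and the $\frac32$-norm of this kernel is at most $\|G\|_3|X|\,\|\tG\|_3\le K\eps|X|$. The addition of a block, from either side, turns $Y$ into a kernel $X$ with
\begin{equation}
|X|=\tr\big((G\circ Y)G^3\big)+\tr(YGS)\le|G\circ Y|\,\|G\|_3^3+\|Y\|_{3/2}\|G\|_3|S|\le K\|Y\|_{3/2}.
\end{equation}
Here we used
\begin{equation}
\label{e:GY}
|G\circ Y|\le\|G\|_3\|Y\|_{3/2}.
\end{equation}
This proves \eqref{e:parts} by induction. A cut next to the last triangle now gives $|\Pi^{(N)}|\le\tr(SY)\le K(K\eps)^N$.

For $|\psi\circ\Pi^{(N)}|$, we apply \eqref{e:split} along $x,w_0,s_1,u_1,t_2,w_2,s_3,u_3,\dots,y$. This path takes one step in each piece. It therefore suffices to bound the $2N+1$ diagrams in which one of these steps carries a factor $\psi$. We cut on each side of the weighted piece and use \eqref{e:parts}.
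\begin{enumerate}[label=(\alph*)]
\item \emph{The weight is in a triangle.} By \eqref{e:basic},
\[
\sum_x\psi(x,w)\Delta(x,w,u)=(WG)(w,u)\,G(w,u)\le\|W\|_{3/2}\|G\|_3\,G(w,u).
\]
The rest of the chain is a kernel $Y$ with $N$ links, so \eqref{e:GY} gives the bound $K(K\eps)^N$.

\item \emph{The weight is in a link.} The two sides are kernels $X,X'$ with $N-1$ links in total. If the weight is on the line $G$, the diagram is
\[
\tr(WX\tG X'^T)\le\|W\|_{3/2}\|\tG\|_3|X|\,|X'|\le K(K\eps)^N .
\]
The weight can be on the line $\tG$ only if $N\ge2$. By \eqref{e:split}, $\psi\circ\tG\le W'$, where $W'=2z[(\psi\circ D)G+DW]$. By \eqref{e:psiE}, $\|W'\|_{3/2}\le K$. The diagram is then at most $\tr(GXW'X'^T)\le K(K\eps)^{N-1}$.

\item \emph{The weight is in a block.} The two sides are kernels $Y(s,t)$ and $Y'(u,w)$ with $N$ links in total. The first term of \eqref{e:B} contributes
\[
\tr\big((G\circ Y)\,G\,(G\circ Y')^T\,W\big)\qquad\text{or}\qquad\tr\big((G\circ Y)\,W\,(G\circ Y')^T\,G\big).
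\]
Each is at most $\|W\|_{3/2}\|G\|_3|G\circ Y|\,|G\circ Y'|\le K(K\eps)^N$. The second term of \eqref{e:B} contributes zero if the weight is $\psi(t,w)$. If the weight is $\psi(s,u)$, we hold $a=o$ fixed, and Lemma~\ref{lem:tet} gives the bound
\[
\|G\|_3^3\|Y\|_{3/2}\|Y'\|_{3/2}\|W\|_{3/2}\le K(K\eps)^N .
\]
\end{enumerate}
This proves \eqref{e:PiN}.
\end{proof}

\subsection{Isolation of leading term}

Suppose that $b=b(z)\le\frac14$. We write $F=G^{-1}$, $\mu=\mu_z$ and $C=C_\mu$. As in \cite{HHS03,Slad22}, we have
\begin{equation}
G=C+CEG,\qquad E=C^{-1}-F=(z-\mu)D+\Sigma,\qquad\Sigma=I-zD-F .
\end{equation}
The kernels $F$ and $E$ are symmetric because $G$ is. Row sums are multiplicative on $\Acal$, so $F$ has row sum $1/\chi(z)=1-\mu$. Our choice of $\mu$ therefore makes the row sum of $E$ vanish. It follows that $|z-\mu|\le|\Sigma|$, and hence
\begin{equation}
\label{e:Ebd}
|z-\mu|\le b,\qquad|\psi\circ E|\le|\Sigma|+|\psi\circ\Sigma|\le b,\qquad|\psi\circ F|\le\mu+b\le2\qquad(\psi\in\Psi).
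\end{equation}

Since $1-\lambda\le2(1-\mu\lambda)$ for $\lambda\in[-1,1]$, we have $\Ecal_D(f)\le2\langle f,C^{-1}f\rangle$. By \eqref{e:psiE} and \eqref{e:Ebd},
\begin{equation}
\label{e:forms}
\Ecal_E(f)\le2b\,\langle f,C^{-1}f\rangle,\qquad\Ecal_F(f)\le4\langle f,C^{-1}f\rangle .
\end{equation}
These inequalities extend from real finitely supported $f$ to all $f\in\ell^2(V)$. Since $E$ is symmetric with row sum zero, $\langle f,Ef\rangle=-\frac12\sum_{x,y}E(x,y)|f(x)-f(y)|^2$, and so $\pm E\preceq2bC^{-1}$. Inversion reverses the order of positive operators, so
\begin{equation}
\label{e:GC}
(1+2b)^{-1}C\preceq G\preceq(1-2b)^{-1}C\preceq2C .
\end{equation}

Suppose in addition that $\eps=\beta(\mu)^{1/(2q)}\le1$. The operators $C$ and $D$ commute, and the spectrum of $D$ lies in $[-1,1]$. Hence $\|DC\|_q^q$ and $\|DC^{1/2}\|_{2q}^{2q}$ are both at most $\beta(\mu)$. With $C=I+\mu DC$ and \eqref{e:GC}, this gives
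\begin{equation}
\label{e:norms}
\|C\|_q\le2,\qquad\|G\|_q\le4,\qquad
\|C^{-1/2}G\|_{2q}\le\|C^{-1/2}GC^{-1/2}\|_\infty\|C^{1/2}\|_{2q}\le2\sqrt2 .
\end{equation}
Finally, $z\le2$ by \eqref{e:Ebd}, so
\begin{equation}
\label{e:tG}
\|\tG\|_q\le2\,\|DC^{1/2}\|_{2q}\|C^{-1/2}G\|_{2q}\le6\eps .
\end{equation}

\subsection{The bootstrap}

The following proposition produces a forbidden interval for the values of $b$.

\begin{prop}
\label{prop:boot}
There is an absolute constant $\beta_0\in(0,1)$ such that if $z\in[0,z_c)$, $\beta(\mu_z)\le\beta_0$ and $b(z)\le\frac14$, then $b(z)\le K\beta(\mu_z)^{1/(2q)}\le\frac18$.
\end{prop}

We have already verified two of the three bounds in \eqref{e:hyp}. The third is the main estimate of the paper.

\begin{prop}
\label{prop:W}
If $z\in[0,z_c)$, $\beta(\mu_z)\le1$ and $b(z)\le\frac14$, then $\|\psi\circ G_z\|_{q/2}\le1100$ for all $\psi\in\Psi$.
\end{prop}

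\begin{proof}[Proof of Proposition~\ref{prop:boot}]
By \eqref{e:norms}, \eqref{e:tG} and Proposition~\ref{prop:W}, the bounds \eqref{e:hyp} hold with $\eps=\beta(\mu_z)^{1/(2q)}$. We apply Proposition~\ref{prop:diagram} and take $\beta_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ir}]
By monotonicity, $\beta(\mu_{z'})\le\beta_0$ for all $z'\in[0,z]$. By Proposition~\ref{prop:boot}, $b$ takes no value in $(\frac18,\frac14]$ on $[0,z]$. Since $b$ is continuous and $b(0)=0$, we conclude that $b(z)\le\frac18$, and hence that $b(z)\le K\eps$. The bound on $|z-\mu_z|$ and \eqref{e:ir} now follow from \eqref{e:Ebd} and \eqref{e:GC}.

Repeated use of \eqref{e:step} gives $G^q\le I+\sum_{j=0}^{q-1}\tG G^j$. By \eqref{e:basic}, the entries of $\tG G^j$ are at most $\|\tG\|_q\|G\|_q^j\le K\eps$. This proves \eqref{e:tri}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
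Hutchcroft proved that every nonunimodular transitive graph obeys the triangle condition \cite{Hutc20} and the bubble condition \cite{Hutc19saw}. We may therefore assume that $\Gr_L$, or $\Gr^n$, is unimodular. It then suffices to show that $\beta(1)\to0$ as $L\to\infty$, or $n\to\infty$. Indeed, if $\beta(1)\le\beta_0$ then \eqref{e:tri} holds for all $z<z_c$, and it extends to $z_c$ by monotone convergence because $G_z(x,y)$ is left-continuous in $z$.

For any transitive graph, let $h(t)=e^{-t(I-D)}(o,o)$. We use the spectral theorem, the inequality $(1-\mu\lambda)^{-1}\le2(1-\lambda)^{-1}$, and $D^2(o,o)=1/\Omega$, to obtain
\begin{equation}
\label{e:betah}
\beta(1)\le2^q\int_0^\infty t^{q-1}\big(D^2e^{-t(I-D)}\big)(o,o)\,dt
\le2^q\int_0^\infty t^{q-1}\min\{\Omega^{-1},h(t)\}\,dt .
\end{equation}
The degrees of $\Gr_L$ and $\Gr^n$ diverge. By dominated convergence, we only need a bound $O(t^{-d/2})$ on their heat kernels, with $d>2q$, which is uniform in $L$ or $n$. In the rest of the proof, $D,\Omega,h$ refer to $\Gr$ itself.

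(i) The bound $v(r)\ge cr^d$ implies the Nash inequality
\begin{equation}
\label{e:Nash}
\|f\|_{\ell^2}^{2+4/d}\le c_1\Ecal_D(f)\|f\|_{\ell^1}^{4/d}
\end{equation}
on any transitive graph \cite{CSC93,Salo95}. By Nash's argument, \eqref{e:Nash} implies $h(t)\le c_2t^{-d/2}$, with $c_2$ depending only on $c_1$ and $d$. Let $D_L$ be the transition matrix of $\Gr_L$. For adjacent $x,y$ in $\Gr$, we average the inequality
\[
|f(x)-f(y)|^2\le2|f(x)-f(w)|^2+2|f(y)-f(w)|^2
\]
over $w$ with $\dist(x,w)\le L-1$, and then sum over $x,y$. Since $v(L)-1\le\Omega v(L-1)$, this gives
\begin{equation}
\Ecal_D(f)\le4\,\frac{v(L)-1}{v(L-1)}\,\Ecal_{D_L}(f)\le4\Omega\,\Ecal_{D_L}(f).
\end{equation}
Thus \eqref{e:Nash} holds for $D_L$ with a constant independent of $L$, and so does the heat kernel bound.

(ii) Since $\Gr$ is infinite, $v(r)\ge r$, so $h(t)=O(t^{-1/2})$. Also, $h$ is decreasing, with $h(0)=1$ and $h'(0)=-1$. Hence $h(t)\le(1+c_3t)^{-1/2}$ for some $c_3>0$. For $n\ge7$, the heat kernel of $\Gr^n$ therefore obeys
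\[
h(t/n)^n\le(1+c_3t/n)^{-n/2}\le(1+c_3t/7)^{-7/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Let $\lambda_i$ be the eigenvalues of $D$. Then $\beta(\mu_z)=|V|^{-1}\sum_i\lambda_i^2(1-\mu_z\lambda_i)^{-3}$. The eigenvalue $1$ contributes $\chi(z)^3/|V|$. The others contribute at most $(2/\kappa)^3D^2(o,o)=8\kappa^{-3}/\Omega$. Now apply \eqref{e:tri}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:W}}

On $\Z^d$, the argument of \cite{Slad22} uses symmetry to bound $|\nabla\hat F|$ by a multiple of $|k|\asymp(1-\hat D)^{1/2}$. The product rule then bounds the second derivative of $\hat G=1/\hat F$ by a multiple of $(1-\hat D)^{-2}$. We replace differentiation by the commutator with a multiplication operator.

Fix $\psi\in\Psi$, with $\Theta$ as in \eqref{e:Theta}. For $\theta\in\Theta$, let $[\theta,X]=\theta X-X\theta$, which has kernel $(\theta(x)-\theta(y))X(x,y)$. The operator $F_\theta=[\theta,F]$ is antisymmetric. The next lemma is our substitute for the bound on $\nabla\hat F$. It extracts a factor $C^{-1/2}$ from $F_\theta$, on the right in one term and on the left in the other.

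\begin{lemma}
\label{lem:P}
Suppose that $b(z)\le\frac14$. There are bounded operators $P_\theta$ such that
\begin{equation}
\label{e:P}
F_\theta=P_\theta C^{-1/2}-C^{-1/2}P_\theta^*,\qquad
\sum_{\theta\in\Theta}P_\theta^*P_\theta\preceq4I,\qquad
\sum_{\theta\in\Theta}P_\theta P_\theta^*\preceq4I .
\end{equation}
Moreover, $\Phi(X)=\frac14\sum_\theta P_\theta^*XP_\theta$ maps $\Mcal$ to itself, and $\|\Phi(X)\|_q\le\|X\|_q$ for $X\succeq0$.
\end{lemma}

\begin{proof}
Let $P_\theta=Q_\theta C^{1/2}$, where
\begin{equation}
(Q_\theta g)(x)=\frac12\sum_yF(x,y)\big(\theta(x)-\theta(y)\big)\big(g(y)-g(x)\big).
\end{equation}
The operator $Q_\theta$ differs from $\frac12F_\theta$ by a bounded real diagonal matrix. Therefore $Q_\theta-Q_\theta^*=F_\theta$, which is the identity in \eqref{e:P}.

By \eqref{e:Ebd}, for every $x$ we have
\begin{equation}
\label{e:row}
\sum_{\theta,y}|F(x,y)|(\theta(x)-\theta(y))^2=|\psi\circ F|\le2 .
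\end{equation}
We apply the Cauchy--Schwarz inequality to the sum over $y$, and then use \eqref{e:row} and \eqref{e:forms}, to get
\begin{equation}
\sum_\theta\|Q_\theta g\|_{\ell^2}^2\le\frac12\sum_{x,y}|F(x,y)|\,|g(x)-g(y)|^2=\Ecal_F(g)\le4\|C^{-1/2}g\|_{\ell^2}^2 .
\end{equation}
This is the first inequality in \eqref{e:P}. Similarly, for a finite family $(g_\theta)$, the Cauchy--Schwarz inequality applied to the sum over both $\theta$ and $y$ gives
\begin{equation}
\Big\|\sum_\theta Q_\theta g_\theta\Big\|_{\ell^2}^2\le\sum_\theta\Ecal_F(g_\theta)\le4\sum_\theta\|C^{-1/2}g_\theta\|_{\ell^2}^2 .
\end{equation}
Thus the map $(g_\theta)\mapsto\sum_\theta P_\theta g_\theta$ has norm at most $2$. So does its adjoint, and this is the second inequality in \eqref{e:P}.

The sum defining $\Phi$ converges weakly, $\Phi$ preserves $\preceq$, and $\Phi(I)\preceq I$. Since $\Gamma$ permutes $\Theta$, conjugation by an element of $\Gamma$ permutes the $P_\theta$. Hence $\Phi$ maps $\Mcal$ to itself. For the same reason, if $X\in\Mcal$ and $X\succeq0$, then the kernel $\sum_\theta|(X^{1/2}P_\theta)(x,y)|^2$ is invariant. By mass transport and \eqref{e:P},
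\begin{equation}
\label{e:trPhi}
\tr\Phi(X)=\frac14\sum_{\theta,x}|(X^{1/2}P_\theta)(x,o)|^2
=\frac14\sum_{\theta,x}|(X^{1/2}P_\theta)(o,x)|^2
=\frac14\sum_\theta(X^{1/2}P_\theta P_\theta^*X^{1/2})(o,o)\le\tr X .
\end{equation}

The bound in $q$-norm now follows by a standard argument. For $s\ge0$ we have $X\preceq sI+(X-sI)_+$, so $\Phi(X)-sI\preceq\Phi((X-sI)_+)$. We compress both sides by the spectral projection of $\Phi(X)$ on $(s,\infty)$, take the trace, and use \eqref{e:trPhi}. The result is
\[
\tr\,(\Phi(X)-sI)_+\le\tr\,(X-sI)_+ .
\]
Integration against $q(q-1)s^{q-2}ds$ gives $\tr\Phi(X)^q\le\tr X^q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
The product rule applied to $FG=I$ gives $[\theta,G]=-GF_\theta G$. A second application gives
\begin{equation}
[\theta,[\theta,G]]=-G\,[\theta,[\theta,F]]\,G-2\,GF_\theta^*GF_\theta G .
\end{equation}
We sum over $\theta$. For $X\in\Acal$, the sum $\sum_\theta[\theta,[\theta,X]]$ converges weakly to $\psi\circ X$, by \eqref{e:Theta} and dominated convergence. Therefore
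\begin{equation}
\label{e:product}
\psi\circ G=-G(\psi\circ F)G-2Z,\qquad Z=\sum_\theta GF_\theta^*GF_\theta G ,
\end{equation}
with $Z\in\Mcal$ and $Z\succeq0$. By \eqref{e:Ebd} and \eqref{e:norms}, the first term obeys
\begin{equation}
\|G(\psi\circ F)G\|_{q/2}\le|\psi\circ F|\,\|G\|_q^2\le32 .
\end{equation}

For the second term, we use $G\preceq2C$, the identity in \eqref{e:P}, and the inequality $(X-Y)^*C(X-Y)\preceq2X^*CX+2Y^*CY$. These give
\begin{equation}
F_\theta^*GF_\theta\preceq4\,C^{-1/2}P_\theta^*CP_\theta C^{-1/2}+4P_\theta P_\theta^* .
\end{equation}
After summation over $\theta$, we obtain
\begin{equation}
Z\preceq16\,(C^{-1/2}G)^*\,\Phi(C)\,(C^{-1/2}G)+16\,G^2 .
\end{equation}
Since $\frac1{2q}+\frac1q+\frac1{2q}=\frac2q$, it follows from H\"older's inequality, Lemma~\ref{lem:P} and \eqref{e:norms} that
\begin{equation}
\|Z\|_{q/2}\le16\,\|C^{-1/2}G\|_{2q}^2\|C\|_q+16\,\|G\|_q^2\le512 .
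\end{equation}
By \eqref{e:product}, $\|\psi\circ G\|_{q/2}\le32+1024\le1100$.
\end{proof}

\subsection{Concluding remarks}

\begin{enumerate}[label=(\roman*)]
\item
The graph distance enters the proof of Theorem~\ref{thm:ir} only through the continuity of $b$. All quantitative estimates use the weights $\psi_f$, which by \eqref{e:psiE} are exactly what is required to compare Dirichlet forms. This is why the constants are absolute, and why no off-diagonal heat kernel estimate is needed.

\item
Theorem~\ref{thm:main} is perturbative. It does not prove the triangle condition on every transitive graph of dimension $d>6$ without spreading out, a statement which includes nearest-neighbour percolation on $\Z^7$.

\item
We have not optimised the error $\beta^{1/(2q)}$ in Theorem~\ref{thm:ir}. In the abelian case the error is $O(\beta)$ \cite{BCHSS05b,Slad06}.

\item
The comparison \eqref{e:ir} is between quadratic forms. On a graph of polynomial growth of degree $d$, one also expects the pointwise estimate $G_{z_c}(x,y)\asymp\dist(x,y)^{-(d-2)}$. As in \cite{Slad22,LS24}, this would call for derivatives of higher order, and we do not prove it here.
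\end{enumerate}

\begin{thebibliography}{99}
\small

\bibitem{AN84}
M.~Aizenman and C.M.~Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} {\bf 36} (1984), 107--143.

\bibitem{BA91}
D.J.~Barsky and M.~Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} {\bf 19} (1991), 1520--1536.

\bibitem{BL76}
J.~Bergh and J.~L\"ofstr\"om. \emph{Interpolation Spaces: An Introduction}. Springer, 1976.

\bibitem{Blan26}
A.~Blanc-Renaudie. Markovian renormalisation for percolation in high-dimension: Semi-decidability of mean field behavior. arXiv:2609.20764.

\bibitem{BHK18}
E.~Bolthausen, R.~van der Hofstad and G.~Kozma. Lace expansion for dummies. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 54} (2018), 141--153.

\bibitem{BCHSS05a}
C.~Borgs, J.T.~Chayes, R.~van der Hofstad, G.~Slade and J.~Spencer. Random subgraphs of finite graphs: I. The scaling window under the triangle condition. \emph{Random Structures Algorithms} {\bf 27} (2005), 137--184.

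\bibitem{BCHSS05b}
C.~Borgs, J.T.~Chayes, R.~van der Hofstad, G.~Slade and J.~Spencer. Random subgraphs of finite graphs: II. The lace expansion and the triangle condition. \emph{Ann. Probab.} {\bf 33} (2005), 1886--1944.

\bibitem{BS85}
D.C.~Brydges and T.~Spencer. Self-avoiding walk in 5 or more dimensions. \emph{Commun. Math. Phys.} {\bf 97} (1985), 125--148.

\bibitem{CS03}
F.~Cipriani and J.-L.~Sauvageot. Derivations as square roots of Dirichlet forms. \emph{J. Funct. Anal.} {\bf 201} (2003), 78--120.

\bibitem{CSC93}
T.~Coulhon and L.~Saloff-Coste. Isop\'erim\'etrie pour les groupes et les vari\'et\'es. \emph{Rev. Mat. Iberoamericana} {\bf 9} (1993), 293--314.

\bibitem{DMPS26}
H.~Duminil-Copin, A.~Markar, R.~Panis and G.~Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438.

\bibitem{DT16}
H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Commun. Math. Phys.} {\bf 343} (2016), 725--745.

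\bibitem{FH17}
R.~Fitzner and R.~van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} {\bf 22} (2017), no.~43.

\bibitem{HHS03}
T.~Hara, R.~van der Hofstad and G.~Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. \emph{Ann. Probab.} {\bf 31} (2003), 349--408.

\bibitem{HS90}
T.~Hara and G.~Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Commun. Math. Phys.} {\bf 128} (1990), 333--391.

\bibitem{HS92}
T.~Hara and G.~Slade. Self-avoiding walk in five or more dimensions. I. The critical behaviour. \emph{Commun. Math. Phys.} {\bf 147} (1992), 101--136.

\bibitem{HN17}
R.~van der Hofstad and A.~Nachmias. Hypercube percolation. \emph{J. Eur. Math. Soc.} {\bf 19} (2017), 725--814.

\bibitem{Hutc19saw}
T.~Hutchcroft. Self-avoiding walk on nonunimodular transitive graphs. \emph{Ann. Probab.} {\bf 47} (2019), 2801--2829.

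\bibitem{Hutc19hyp}
T.~Hutchcroft. Percolation on hyperbolic graphs. \emph{Geom. Funct. Anal.} {\bf 29} (2019), 766--810.

\bibitem{Hutc20}
T.~Hutchcroft. Nonuniqueness and mean-field criticality for percolation on nonunimodular transitive graphs. \emph{J. Amer. Math. Soc.} {\bf 33} (2020), 1101--1165.

\bibitem{Hutc22}
T.~Hutchcroft. On the derivation of mean-field percolation critical exponents from the triangle condition. \emph{J. Stat. Phys.} {\bf 189} (2022), no.~6.

\bibitem{LS24}
Y.~Liu and G.~Slade. Gaussian deconvolution and the lace expansion. arXiv:2310.07635.

\bibitem{LP16}
R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{Nach09}
A.~Nachmias. Mean-field conditions for percolation on finite graphs. \emph{Geom. Funct. Anal.} {\bf 19} (2009), 1171--1194.

\bibitem{NP12}
A.~Nachmias and Y.~Peres. Non-amenable Cayley graphs of high girth have $p_c<p_u$ and mean-field exponents. \emph{Electron. Commun. Probab.} {\bf 17} (2012), no.~57.

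\bibitem{PX03}
G.~Pisier and Q.~Xu. Non-commutative $L^p$-spaces. In \emph{Handbook of the Geometry of Banach Spaces}, Vol.~2, 1459--1517. North-Holland, 2003.

\bibitem{Salo95}
L.~Saloff-Coste. Isoperimetric inequalities and decay of iterated kernels for almost-transitive Markov chains. \emph{Combin. Probab. Comput.} {\bf 4} (1995), 419--442.

\bibitem{Scho01}
R.H.~Schonmann. Multiplicity of phase transitions and mean-field criticality on highly non-amenable graphs. \emph{Commun. Math. Phys.} {\bf 219} (2001), 271--322.

\bibitem{Simo05}
B.~Simon. \emph{Trace Ideals and Their Applications}, 2nd ed. American Mathematical Society, 2005.

\bibitem{Slad06}
G.~Slade. \emph{The Lace Expansion and its Applications}. Lecture Notes in Mathematics 1879. Springer, 2006.

\bibitem{Slad22}
G.~Slade. A simple convergence proof for the lace expansion. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 58} (2022), 26--33.

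\bibitem{ST24}
P.~Spanos and M.~Tointon. Spread-out percolation on transitive graphs of polynomial growth. Preprint, 2024.

\end{thebibliography}

\end{document}
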